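# Cycles on degenerate simplices and the motivic cohomology of non-reduced rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the relative motivic cohomology of $k[t]/t^m$ is computed, integrally and over any field, by the algebraic cycles on the simplices $x_0+\dots+x_n=t^m$ that avoid the origin and meet all faces properly. This gives a spectral sequence from groups of cycles to $K_*(k[t]/t^m,(t))$. The result is a special case of a theorem for all local rings essentially of finite type over a field. We also determine the original additive Chow groups $SH^q(k,n)$ of Bloch and Esnault, for all $q\ge1$, all $n$ and all perfect fields $k$.

## 1. Introduction

### 1.1. The problem and previous results

Bloch's higher Chow groups do not see nilpotents. Bloch and Esnault [BE1] proposed to remedy this by degenerating the algebraic simplices to
$$Q^n=\{x_0+\dots+x_n=0\}\subset\mathbb A^{n+1}_k .$$
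They defined $SH^q(k,n)$ as the $n$-th homology of the complex of codimension $q$ cycles on $Q^\bullet$ that avoid the origin and meet the faces properly, and they asked what these groups are.

This began the search for cycle complexes with a spectral sequence converging to $K_*(k[t]/t^m,(t))$, or more generally to the $K$-theory of a smooth variety relative to a divisor [BE2, KL, BS]. For example, Ünver [U, §7.2.4] expects a weight two complex for the dual numbers in characteristic $p\ge5$ whose first cohomology is $k\oplus k$.

The best previous results are of three kinds.

* **Milnor degree.** Bloch and Esnault proved $SH^n(k,n)\cong\Omega_k^{n-1}$. Rülling [R] identified the cubical additive Chow groups of zero-cycles with big de Rham–Witt forms. Comparisons with relative Milnor $K$-theory are due to Park–Ünver [PU], Gupta–Krishna [GK] and Park [P2].
* **Maps in other degrees.** There are regulators on one-cycles [P1, U], a surjectivity theorem for Park's regulator [KL], and Chern classes with modulus [IK].
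* **Trace methods.** Elmanto and Morrow [EM] constructed motivic complexes $\mathbb Z(q)^{\rm mot}$ for all qcqs schemes over a field, with a spectral sequence to $K$-theory; see [Bo] for calculations. For a local ring, $\tau^{\le q}\mathbb Z(q)^{\rm mot}$ is the *lisse* motivic complex $\mathbb Z(q)^{\rm lse}$. This is the homotopy colimit of the motivic complexes of all smooth algebras mapping to the ring. The relation to Chow groups with modulus is left as a hope in [EM, §1.4].

To my knowledge, none of the additive or modulus cycle complexes has been computed in all degrees in any weight $q\ge 2$.

### 1.2. Results

Let $k$ be a field. A $k$-algebra is *essentially smooth* if it is a localization of a smooth one. Let $A$ be an essentially smooth domain.

A **model** over $A$ is a simplicial $A$-algebra $P_\bullet$ with flat degeneracy maps, such that each $P_n$ is a polynomial $A$-algebra in finitely many variables. Write $|P_\bullet|$ for the derived (animated) ring it represents, and put
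$$Y^n=\operatorname{Spec}P_n,\qquad D=\operatorname{Spec}\pi_0P_\bullet\subset Y^n .$$
The *faces* of $Y^n$ are the images of the closed immersions $Y^m\to Y^n$ attached to injections $[m]\to[n]$. Every finitely generated $A$-algebra has a model, namely a free simplicial resolution of finite type.

The basic example, for $a\in A$, is
$$\Delta^n_a=\operatorname{Spec}A[x_0,\dots,x_n]/(x_0+\dots+x_n-a).$$
This is the bar construction of the derived quotient of $A$ by $a$. It is a model of $A/a$ if $a\ne0$, and of the square-zero extension $A\oplus A[1]$ if $a=0$.

**Definition.** Let $z^q(Y^\bullet)_n$ be the group of codimension $q$ cycles on $Y^n$ that are disjoint from $D$ and meet all faces properly. The alternating sum of the face maps makes $z^q(Y^\bullet)$ a complex.

For $\Delta_1^\bullet$ this is Bloch's complex, and for $\Delta^\bullet_0$ it is the complex of Bloch and Esnault.

**Theorem A.** *Let $P_\bullet$ be a model over $A$ such that $\pi_0P_\bullet$ is local or zero. For every $q\ge1$ there is a natural fibre sequence*
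$$z^q(Y^\bullet)[-2q]\longrightarrow\mathbb Z(q)(A)\longrightarrow\mathbb Z(q)^{\rm lse}(|P_\bullet|).$$

Every local ring $B$ essentially of finite type over $k$ has a model over some $A$. Applying the theorem to $Y^\bullet$ and to $Y^\bullet\times_A\Delta^\bullet_1$ gives
$$\big(\tau^{\le q}\mathbb Z(q)^{\rm mot}(B)\big)[2q]\simeq z^q(Y^\bullet\times_A\Delta_1^\bullet)/z^q(Y^\bullet),$$
whatever the singularities of $B$.

**Corollary B.** *Let $(B,\mathfrak m)$ be a finite-dimensional local $k$-algebra with residue field $k$, and let $Y^\bullet$ be a model of $B$ over $k$. Then*
$$H_n(z^q(Y^\bullet))\cong H^{2q-n-1}_{\rm mot}(B,\mathfrak m;\mathbb Z(q)).$$
*These groups form the $E_2$-page of a spectral sequence converging to $K_{n+1}(B,\mathfrak m)$, which degenerates rationally. For $B=k[t]/t^m$ one can take $Y^n=\{x_0+\dots+x_n=t^m\}$.*

Let $\mathbb W_r(k)$ denote the big Witt vectors of length $r$. If $k$ is perfect of characteristic $p$, then by [EM, Example 1.13] the homology for $k[t]/t^m$ is $\mathbb W_{mq}(k)/V_m\mathbb W_q(k)$, concentrated in degree $n=2q-2$. For $m=q=2$ and $p\ge5$ this is the group $k\oplus k$ expected in [U]. Its classes are represented by one-cycles on the threefold $x_0+x_1+x_2=t^2$.

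Next let $i:D\to X$ be an effective Cartier divisor on a smooth $k$-variety. Let $\Delta^n_D$ be the subscheme of the vector bundle $\mathcal O(D)^{n+1}$ on which $\sum x_i$ equals the canonical section. The definition above gives a complex of Zariski sheaves $z^q_{X,D}$ on $X$.

**Corollary C.** *There is an equivalence of complexes of Zariski sheaves*
$$z^q_{X,D}[-2q]\simeq\tau^{\le q}\operatorname{fib}\big(\mathbb Z(q)_X\to Ri_*\mathbb Z(q)^{\rm mot}_D\big).$$

Finally, we answer the question of [BE1]. Here $\Omega_k^j$ denotes absolute differential forms.

**Theorem D.** *For every field $k$ and every $q\ge1$,*
$$SH^q(k,n)\cong H^{2q-n-1}\operatorname{fib}\big(\mathbb Z(q)^{\rm lse}(k\oplus k[1])\to\mathbb Z(q)(k)\big).$$

1. *If $k$ has characteristic $0$, then $SH^q(k,n)\cong\Omega_k^{2q-n-1}$ for $q\le n\le 2q-1$, and it vanishes otherwise.*
2. *If $k$ is perfect of characteristic $p>0$, then $SH^q(k,2q-1)\cong\mathbb W_q(k)$, and $SH^q(k,n)=0$ for $n\ne2q-1$.*

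Comparison with the known $K$-groups [H] shows that in characteristic zero
$$\bigoplus_qSH^q(k,n)\cong K_n(k[t]/t^2,(t)).$$
This can fail in positive characteristic. For $k=\mathbb F_3$ and $n=3$, the two sides are $(\mathbb Z/3)^2$ and $\mathbb Z/9$.

**Scope.** We do not compare our complexes with the cubical modulus complexes of [BE2, KL, BS], nor with the particular cycle group and regulators of [U]. The conjectures in those specific formulations are not settled here.

### 1.3. Method

The proof has two independent parts. Theorem 3.1 shows that classes on $Y^\bullet$ supported away from $D$ can be moved into codimension $q$ and into good position. Theorem 6.1 shows that the Zariski localization of $Y^\bullet$ along $D$ computes lisse motivic cohomology, without henselization.

Several ideas come from earlier work. Cohomology with supports on simplices is used as in [FS, Le]. The subdivision in §4 adapts Bloch's [Bl]; the new point is to perform it without letting supports meet $D$. The use of a torus orbit in a Hilbert scheme is as in [T], and Lemma 6.3 is a variant of Suslin's rational contractibility [Sus]. The simplices $\Delta_a^\bullet$ also occur in analytic $K$-theory [KST].

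## 2. Preliminaries

Complexes are viewed in the derived $\infty$-category, and all colimits of complexes are homotopy colimits. We write $|\cdot|$ for geometric realization and $\pi_j$ for homology. Presheaves on smooth $k$-schemes are extended to essentially smooth schemes by filtered colimits. The symbol $R\Gamma$ denotes Zariski hypercohomology of the sheafification. It commutes with colimits of coefficients, since our schemes are noetherian of finite dimension.

Fix $q\ge1$ and put $E(X)=R\Gamma(X,\mathbb Z(q))[2q]$. We use the following standard facts [MVW, Bl]. Over an imperfect field they follow by continuity from the prime field.

**(M1)** $E$ is $\mathbb A^1$-invariant. On local rings, $\mathbb Z(q)$ lies in cohomological degrees $\le q$.

**(M2)** If $Z\subset X$ is closed of codimension $\ge q$, then the cohomology with supports $E_Z(X)$ is concentrated in degree $0$. There it is the group of codimension $q$ cycles supported on $Z$. This identification is compatible with pullback whenever the preimage of $Z$ again has codimension $\ge q$.

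**(M3)** Put $F=\mathbb Z_{\rm tr}(\mathbb P^q)/\mathbb Z_{\rm tr}(\mathbb P^{q-1})$. The Suslin complex $C_*F$ is Zariski locally quasi-isomorphic to $\mathbb Z(q)[2q]$ [MVW, Theorem 15.2].

The functor $\mathbb Z(q)^{\rm lse}$ is the left Kan extension of $\mathbb Z(q)$ from smooth algebras to derived algebras. One may use smooth algebras over $k$ or over the prime field, because $k$ is ind-smooth over the latter. From [EM, Theorems 1.10 and 1.14] we use:

**(M4)** For a local $k$-algebra $B$, one has $\mathbb Z(q)^{\rm lse}(B)\simeq\tau^{\le q}\mathbb Z(q)^{\rm mot}(B)$. If $B$ is Artinian, the truncation is unnecessary.

**Until §7, the field $k$ is infinite.** We use general position in the following form, which is the theorem on fibre dimensions after spreading out.

**(GP)** Let $M$ be essentially smooth and $\mathbb V$ an affine space over $k$. If $H\subset M\times\mathbb V$ is closed of codimension $\ge q$, then its fibre over a general $c\in\mathbb V(k)$ has codimension $\ge q$ in $M$.

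For $v\in\mathbb A^q(k)=(\mathbb P^q\setminus\mathbb P^{q-1})(k)$, put
$$F_v=\mathbb Z_{\rm tr}(\mathbb P^q)/\mathbb Z_{\rm tr}(\mathbb P^q\setminus v).$$
For a presheaf $\mathcal F$, write $\mathcal F^{X}=\mathcal F(-\times X)$.

**Lemma 2.1.** *Let $\Lambda$ be a colimit-preserving functor from complexes of presheaves to complexes. Suppose that, for every presheaf $\mathcal F$, the evaluations at $0$ and $1$ induce the same map $\pi_*\Lambda(\mathcal F^{\mathbb A^1})\to\pi_*\Lambda(\mathcal F)$. Then $\Lambda(F)\to\Lambda(C_*F)$ and $\Lambda(F)\to\Lambda(F_v)$ are equivalences.*

*Proof.* The hypothesis implies that $\Lambda$ inverts $\mathbb A^1$-homotopy equivalences. Each map $F\to F^{\Delta^r}$ is such an equivalence, and $C_*F=|F^{\Delta^\bullet}|$. The inclusion $\mathbb P^{q-1}\to\mathbb P^q\setminus v$ is another, being the zero section of a line bundle. ∎

## 3. Cohomology with supports

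Let $P_\bullet$ be any model over $A$, and put $S=\operatorname{Spec}A$. Let $\mathfrak a_n\subset P_n$ be the ideal of $D$, and put $L_n=(1+\mathfrak a_n)^{-1}P_n$.

**Theorem 3.1.** *The cycle class map is an equivalence*
$$z^q(Y^\bullet)\simeq\operatorname{fib}\big(E(A)\to|E(L_\bullet)|\big).$$

In this section we reduce the theorem to a vanishing statement, which is proved in §5.

Call a closed set $Z\subset Y^n$ *good* if it meets every face, including $Y^n$ itself, in codimension $\ge q$ in that face. Since the degeneracies are flat, preimages of good sets under all structure maps are good. An *admissible pair* $(W,Z)$ in $Y^n$ consists of closed sets $Z\subset W$ with $Z$ good and $W\cap D=\emptyset$. Put
$$\Psi_n(\mathcal F)=\operatorname*{colim}_{(W,Z)\text{ admissible}}R\Gamma_{W\setminus Z}(Y^n\setminus Z,\mathcal F).$$

By (M2), $\operatorname{colim}_ZE_Z(Y^n)=z^q(Y^\bullet)_n$. By (M1), $\operatorname{colim}_WE_W(Y^n)$ is the fibre of $E(A)\to E(L_n)$. The cycle class map is induced by $E_Z\to E_W$. So by (M3), Theorem 3.1 says that
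$$|\Psi_\bullet(C_*F)|=0.\tag{3.1}$$

We need an elementary fact about a simplicial ring. Let $x$ be an $n$-simplex all of whose faces vanish, and let $u$ be any $n$-simplex, with class $\bar u\in\pi_0$. Then
$$[ux]=\bar u\,[x]\quad\text{in }\pi_n.\tag{3.2}$$
To see this, contract $u$ to one of its vertices and multiply the homotopy by $x$.

**Lemma 3.2.** *The map $P_\bullet\to L_\bullet$ is a weak equivalence.*

*Proof.* If $D=\emptyset$, both sides are contractible. Otherwise $P_n\subset L_n$. Suppose that all faces of $x/u$ vanish, where $u\in1+\mathfrak a_n$. Then the faces of $x$ vanish, and $[x/u]=[x]$ by (3.2). This proves surjectivity on $\pi_n$.

If a cycle $x\in P_n$ equals $d_0(y/u)$ and the other faces of $y$ vanish, then $[x]=[x\,d_0u]=[d_0y]=0$ in $\pi_nP_\bullet$. This proves injectivity. ∎

### A description independent of the model

Let $\mathcal T$ be the category of triples $t=(V,W,Z)$, where $V$ is an affine space over $S$, the sets $Z\subset W\subset V$ are closed, and $\operatorname{codim}Z\ge q$. A morphism $(V',W',Z')\to(V,W,Z)$ is an $S$-morphism $f:V'\to V$ with $f^{-1}W\subset W'$ and $f^{-1}Z\subset Z'$. Then
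$$G_{\mathcal F}(t)=R\Gamma_{W\setminus Z}(V\setminus Z,\mathcal F)$$
is contravariant in $t$.

For an ordinary $A$-algebra $R$, let $\mathcal T(R)$ be the category of triples equipped with a base point $b\in(V\setminus W)(R)$. Put
$$\Psi(R,\mathcal F)=\operatorname*{colim}_{\mathcal T(R)^{\rm op}}G_{\mathcal F}.$$

For a functor $X$ from $\mathcal T$ to spaces, write $X\otimes G_{\mathcal F}$ for the homotopy coend. It preserves colimits in $X$, and $\operatorname{Hom}(t,-)\otimes G_{\mathcal F}=G_{\mathcal F}(t)$. Taking $X(t)=(V\setminus W)(R)$ gives $\Psi(R,\mathcal F)$. In particular, $\Psi(R,\mathcal F)$ commutes with filtered colimits in $R$ and with all colimits in $\mathcal F$.

For $t=(V,W,Z)$, define simplicial sets
$$X_n(t)=\{f:Y^n\to V\mid f(D)\cap W=\emptyset\},\qquad X_n^g(t)=\{f\in X_n(t)\mid f^{-1}Z\text{ is good}\}.$$
Both are functorial in $t$.

**Lemma 3.3.** *The inclusion $X^g_\bullet(t)\subset X_\bullet(t)$ is a weak equivalence.*

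*Proof.* Write $V=\mathbb A^d_S$. Then $X_\bullet(t)$ is a union of components of the simplicial group $P_\bullet^d$, so it is a Kan complex. It suffices to show that any $f\in X_n(t)$ whose faces lie in $X^g$ is homotopic, relative to its boundary, to a simplex of $X^g$. Induction on skeleta then gives a deformation retraction.

Let $g_1,\dots,g_r$ generate the ideal $\mathfrak a_n\cdot\bigcap_i\ker d_i$; for $n=0$ this means $\mathfrak a_0$. Its zero set is the union of $D$ and the proper faces. For $c_1,\dots,c_r\in k^d$, put $f_c=f+\sum g_ic_i$. By (3.2), $f_c$ is homotopic to $f$ relative to the boundary.

Away from the common zeros of the $g_i$, the map $(y,c)\mapsto f_c(y)$ is smooth. By (GP), $f_c^{-1}Z$ has codimension $\ge q$ there for general $c$. On $D$ and on the proper faces we have $f_c=f$. Hence $f_c^{-1}Z$ is good. ∎

The functor $X^g_n$ is the filtered colimit of the functors $\operatorname{Hom}((Y^n,W,Z),-)$ over admissible pairs. Thus $X_n^g\otimes G_{\mathcal F}=\Psi_n(\mathcal F)$.

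All closed points of $\operatorname{Spec}L_n$ lie in $D$. So Lemma 3.2 gives a weak equivalence $X_\bullet(t)\to(V\setminus W)(L_\bullet)$. Together with Lemma 3.3, this yields
$$|\Psi_\bullet(\mathcal F)|\simeq|\Psi(L_\bullet,\mathcal F)|.\tag{3.3}$$
If $P_\bullet$ is a model of an ordinary ring $R$, then $X_\bullet(t)\to(V\setminus W)(R)$ is a weak equivalence, and so
$$|\Psi_\bullet(\mathcal F)|\simeq\Psi(R,\mathcal F).\tag{3.4}$$

Let $\mathcal I$ be the poset of nonempty subsets of $[n]$, and let $Y^I\subset Y^n$ be the face indexed by $I\in\mathcal I$. An admissible pair $(W,Z)$ in $Y^n$ gives a diagram
$$t_I=(Y^I,\,W\cap Y^I,\,Z\cap Y^I)$$
in $\mathcal T(R)$, with base points $b:D\to Y^I$.

**Lemma 3.4.** *Let $P_\bullet$ be a model of an ordinary ring $R$. Every class in $\pi_*\Psi(R,\mathcal F)$ comes from $\operatorname{colim}_{\mathcal I^{\rm op}}G_{\mathcal F}(t_I)$ for some $n\ge1$ and some admissible pair in $Y^n$.*

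*Proof.* By (3.4), the class comes from the $n$-skeleton of $\Psi_\bullet(\mathcal F)$ for some $n\geq1$. This skeleton is the finite colimit of $\Psi_{|I|-1}(\mathcal F)$ over $\mathcal I^{\rm op}$ [Lu, Lemma 1.2.4.17]. Every admissible pair in a face extends to $Y^n$, by pullback along a codegeneracy. So the skeleton is the filtered colimit, over $(W,Z)$, of the stated complexes. ∎

## 4. The moving lemma

Let $P_\bullet$ be a model of an ordinary ring $R$. Fix $n\ge1$ and put $Y=Y^n$. A non-closed subset of $Y$ may meet all faces in codimension $\ge q$ although its closure does not. The next result repairs this by a subdivision that respects base points.

**Proposition 4.1.** *Let $W\subset Y$ be closed and disjoint from $D$. Let $N\subset Y$ be a subset such that, for every $I\in\mathcal I$, the closure of $N\cap Y^I$ has codimension $\ge q$ in $Y^I$. Then there exist*

* *a finite poset $\mathcal Q$ and an order-preserving map $m:\mathcal Q\to\mathcal I$,*
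* *a functor $x\mapsto t_x=(V_x,W_x,Z_x)$ from $\mathcal Q$ to $\mathcal T(R)$, and*
* *base-point-preserving $S$-morphisms $\varphi_x:V_x\to Y^{m(x)}$, natural in $x$,*

*with the following properties:*

1. *For each $I$, the poset $\{x: m(x)\subset I\}$ is contractible.*
2. *$W_x=\varphi_x^{-1}W$ and $Z_x\supset W_x\cap\overline{\varphi_x^{-1}N}$.*

*Proof.* Choose $h\in\mathfrak a_n$ vanishing nowhere on $W$. For each $I$, choose an isomorphism $Y^I\cong S\times\mathbb A^{d_I}$, so that $\mathbb A^{d_I}$ acts on $Y^I$ by translations. These choices need not be compatible.

Let $\kappa=(I_0\subsetneq\dots\subsetneq I_l)$ be a chain and $y\in Y^{I_0}$. Define $\mu_\kappa(y,(a_I)_{I\in\kappa})\in Y^{I_l}$ by translating $y$ by $a_{I_0}$ in $Y^{I_0}$, then by $a_{I_1}$ in $Y^{I_1}$, and so on. Setting $a_I=0$ has the same effect as deleting $I$ from the chain.

**Step 1: a fan.** For each chain $\kappa$ and each $K\in\kappa$, put
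$$\kappa^+=\{I\in\kappa: I\supsetneq K\},\qquad M=Y^K\times\prod_{I\in\kappa^+}\mathbb A^{d_I}.$$
Successive translation defines a smooth map $\nu:M\to Y^{\max\kappa}$. Hence
$$H=\nu^{-1}\big(\overline{N\cap Y^{\max\kappa}}\big)$$
has codimension $\ge q$ in $M$. The torus $\mathbb G_m^{\kappa^+}$ acts on $M$ by scaling the factors $\mathbb A^{d_I}$.

Spread $Y^K$ out to a variety and choose a projective compactification of it. Compactify each $\mathbb A^{d_I}$ to $\mathbb P^{d_I}$. This gives a projective variety $\bar M$ with a linearized torus action. Let $\bar H\subset\bar M$ be the closure of $H$. In an equivariant projective embedding of the Hilbert scheme, the orbit map $s\mapsto[s^{-1}\bar H]$ has coordinates that are constant multiples of monomials $s^\chi$. Let $\Xi_{\kappa,K}\subset\mathbb Z^{\mathcal I}$ be the finite set of exponents that occur.

Choose a rational simplicial fan $\Sigma$ with support $\mathbb R_{\ge0}^{\mathcal I}$, fine enough for the following to hold. For each cone $\sigma$ and each $(\kappa,K)$, one of the linear forms in $\Xi_{\kappa,K}$ is minimal throughout $\sigma$. Identify each cone with the set of primitive generators $\rho=(\rho_I)_I$ of its rays. Introduce one variable $u_\rho$ for each ray, and put
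$$s_I(u)=\prod_\rho u_\rho^{\rho_I},\qquad O_\sigma=\{u: u_\rho\ne0\text{ for }\rho\notin\sigma\},\qquad O=\bigcup_{\sigma}O_\sigma .$$

If $\chi_0\in\Xi_{\kappa,K}$ is minimal on $\sigma$, then every $s(u)^{\chi-\chi_0}$ is regular on $O_\sigma$. So the map $u\mapsto[s(u)^{-1}\bar H]$ extends to $O$. Pulling back the universal family gives a closed set $\mathcal H_{\kappa,K}\subset M\times O$ with two properties:

* **(a)** Every fibre of $\mathcal H_{\kappa,K}$ over $O$ has codimension $\ge q$.
* **(b)** $\mathcal H_{\kappa,K}$ contains every $(\xi,u)$ such that $s_I(u)\ne0$ for all $I\in\kappa^+$ and $\nu(s(u)\cdot\xi)\in N$.

**Step 2: the poset.** For a cone $\tau$, let $\kappa(\tau)\subset\mathcal I$ be the set of coordinates that vanish identically on $\tau$. Call $\tau$ *allowed* if $\kappa(\tau)$ is a nonempty chain.

Let $\mathcal Q$ consist of the triples $x=(J,\tau,\sigma)$ with $\tau\subset\sigma$ allowed, $J\in\mathcal I$ and $J\subset\min\kappa(\tau)$. Order them by
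$$(J',\tau',\sigma')\le(J,\tau,\sigma)\iff J'\subset J\ \text{ and }\ \tau\subset\tau'\subset\sigma'\subset\sigma .$$
Put $m(x)=\max\kappa(\tau)$.

To prove (1), let $\mathcal Q'_I$ be the poset of pairs $(J,\kappa)$, where $\kappa$ is a nonempty chain with $J\subset\min\kappa$ and $\max\kappa\subset I$. It is ordered by inclusion in both entries. It is contractible, by the natural inequalities
$$(J,\kappa)\le(J,\kappa\cup\{I\})\ge(J,\{I\})\le(I,\{I\}).$$

Map $\{x:m(x)\subset I\}$ to $\mathcal Q'_I$ by $x\mapsto(J,\kappa(\tau))$. The preimage of the set of elements $\le(J,\kappa)$ is the product of $\{J':J'\subset J\}$ with the poset of intervals in
$$\Sigma_\kappa=\{\tau:\emptyset\ne\kappa(\tau)\subset\kappa\}.$$
The first factor has a greatest element. The second is homotopy equivalent to $\Sigma_\kappa$, and hence to the union of the relative interiors of the cones in $\Sigma_\kappa$. This union is
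$$\{v\in\mathbb R^{\mathcal I}_{\ge0}:\emptyset\ne\{I':v_{I'}=0\}\subset\kappa\}.$$
It is star-shaped about any point whose set of vanishing coordinates is exactly $\kappa$. Quillen's Theorem A now gives (1).

**Step 3: the cells.** Introduce one variable $w_\rho$ for each ray. For $x=(J,\tau,\sigma)$, put
$$V_x=\{(y,w): y\in Y^J,\ \ w_\rho=0\text{ for }\rho\in\tau,\ \ w_\rho=h(y)\text{ for }\rho\notin\sigma\}.$$
This is an affine space over $S$. It has the base point $(b,0)$, because $h(b)=0$. If $x'\le x$, then $V_{x'}\subset V_x$.

On the open set $V_x^h$ where $h(y)\ne0$, put $u=w/h(y)$. Then $V^h_x=(Y^J\cap\{h\ne0\})\times C_x$, where
$$C_x=\{u: u_\rho=0\text{ for }\rho\in\tau,\ u_\rho=1\text{ for }\rho\notin\sigma\}\subset O.$$

Choose an integer $e$ greater than the degree of every $s_I$. Then $\lambda_I=h^es_I(w/h)$ is a polynomial in $h$ and $w$ that is divisible by $h$. For $c=(c_I)\in\mathbb V(k)$, where $\mathbb V=\prod_{I\in\mathcal I}\mathbb A^{d_I}$, define
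$$\varphi_x(y,w)=\mu_{\kappa(\tau)}\big(y,(\lambda_Ic_I)_{I\in\kappa(\tau)}\big).$$
The function $\lambda_I$ vanishes on $V_x$ when $I\notin\kappa(\tau)$. So the maps $\varphi_x$ are compatible with the inclusions $V_{x'}\subset V_x$. They also preserve base points.

If $h(y)=0$, then $\varphi_x(y,w)=y\notin W$. Therefore
$$W_x:=\varphi_x^{-1}W\subset V_x^h.\tag{4.1}$$
Put
$$Z_x=W_x\cap\bigcup_{x_1\ge x}\overline{\varphi_{x_1}^{-1}N}.$$
Then $Z_x\cap V_{x'}\subset Z_{x'}$ for $x'\le x$, and (2) holds. It remains to show that $Z_x$ has codimension $\ge q$ for general $c$.

**Step 4: codimension.** By (4.1), we may work where $h\neq0$. For $x=(J,\tau,\sigma)$, let $V_x^\circ\subset V_x^h$ be the open set where $u_\rho\ne0$ for all $\rho\notin\tau$.

Let $x\le x_1=(J_1,\tau_1,\sigma_1)$. Then $V^h_{x_1}$ is the union of the sets $V^\circ_{x_2}$, where $x_2=(J_1,\tau_2,\sigma_1)$ and $\tau_1\subset\tau_2\subset\sigma_1$. The intersection $V_x^h\cap V_{x_2}^h$ is either empty or equal to $V^h_{x_3}$, with $x_3=(J,\tau\cup\tau_2,\sigma)$. So it suffices to prove the following claim.

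*Claim.* For $x_3\le x_2$ and general $c$, the closure of $\varphi_{x_2}^{-1}N\cap V^\circ_{x_2}$ meets $V_{x_3}^h$ in codimension $\ge q$ in $V_{x_3}^h$.

Write $x_2=(J_2,\tau_2,\sigma_2)$ and $\kappa=\kappa(\tau_2)$. Choose $K\in\kappa(\sigma_2)$. Then $s_K=1$ on $C_{x_2}$. Let $z\in Y^K$ be the point reached in the definition of $\varphi_{x_2}$ just after the translation indexed by $K$. Define
$$\psi:V_{x_2}^h\times\mathbb V\to M\times O,\qquad(y,u,c)\mapsto\big(z,\ (h(y)^ec_I)_{I\in\kappa^+},\ u\big).$$
On $V^\circ_{x_2}$, the functions $s_I$ with $I\in\kappa$ are nowhere zero. By (b), the closure in the claim lies in the fibre over $c$ of the closed set $\psi^{-1}\mathcal H_{\kappa,K}$.

We have $z=z_0+h(y)^ec_K$, where $z_0$ depends only on $y$, $u$ and the $c_I$ with $I\subsetneq K$. Since $h(y)$ is invertible, we may take $z$ and the $h(y)^ec_I$ as coordinates in place of $c_K$ and the $c_I$ with $I\in\kappa^+$. In these coordinates the restriction
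$$\psi:V^h_{x_3}\times\mathbb V\to M\times C_{x_3}$$
is a projection, and is smooth. By (a), the preimage of $\mathcal H_{\kappa,K}$ under this restriction has codimension $\ge q$. Now (GP) proves the claim.

Only finitely many conditions have been imposed on $c$, so one choice satisfies all of them. ∎

## 5. Proof of Theorem 3.1

By (3.1) and (3.3), it suffices to prove the following.

**Proposition 5.1.** *For every $A$-algebra $R$, one has $\Psi(R,C_*F)=0$.*

*Proof.* By passage to filtered colimits, we may assume that $R$ is finitely generated. Choose a model of $R$.

**Step 1: homotopy invariance.** We check that $\Psi(R,-)$ satisfies the hypothesis of Lemma 2.1. Represent a class $\alpha\in\pi_*\Psi(R,\mathcal F^{\mathbb A^1})$ on a diagram $(t_I)$, as in Lemma 3.4. Choose $h\in\mathfrak a_n$ vanishing nowhere on $W$.

Let $t_I\times\mathbb A^1$ be the triple obtained by taking products with $\mathbb A^1$, with base point $(b,0)$. Where $h\ne0$, pullback along $(y,w)\mapsto(y,w/h(y))$ sends sections of $\mathcal F^{\mathbb A^1}$ on $Y^I$ to sections of $\mathcal F$ on $Y^I\times\mathbb A^1$. The supports lie in $\{h\ne0\}$, so excision gives maps
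$$G_{\mathcal F^{\mathbb A^1}}(t_I)\to G_{\mathcal F}(t_I\times\mathbb A^1),$$
natural in $I$. Let $\beta$ be the image of $\alpha$.

The sections $w=0$ and $w=h(y)$ are both natural transformations $t_I\to t_I\times\mathbb A^1$ in $\mathcal T(R)$. They pull $\beta$ back to the evaluations of $\alpha$ at $0$ and at $1$. Hence both evaluations have the same image as $\beta$ in the colimit $\Psi(R,\mathcal F)$.

Lemma 2.1 now gives
$$\Psi(R,C_*F)\simeq\Psi(R,F)\simeq\Psi(R,F_v)$$
for every $v$. It therefore suffices to show that each class $\alpha\in\pi_*\Psi(R,F)$ dies in $\Psi(R,F_v)$ for some $v$.

**Step 2: the choice of $v$.** Represent $\alpha$ on a diagram $(t_I)$ attached to an admissible pair $(W,Z)$. Let $F_I$ be the Zariski sheaf on $Y^I$ associated with $F$. These sheaves form a system under restriction to faces. This system is the filtered union of its subsystems generated by finitely many local sections.

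Cohomology commutes with filtered colimits. So $\alpha$ comes from a subsystem $(F'_I)$ generated by finitely many finite correspondences $\Gamma_j$ from open sets $U_j\subset Y^{I_j}$ to $\mathbb P^q$. Put
$$N=Z\cup\bigcup_j\{y\in U_j:(y,v)\in\operatorname{Supp}\Gamma_j\}.$$

The set $\operatorname{Supp}\Gamma_j\cap(Y^I\times\mathbb A^q)$ is quasi-finite over $Y^I$. Hence its closure has codimension $\ge q$ in $Y^I\times\mathbb A^q$. By (GP), we can choose $v$ so that $N$ satisfies the hypothesis of Proposition 4.1.

Let $F''_I$ be the image of $F'_I$ in the sheaf associated with $F_v$. By construction, its stalks vanish outside $N$.

**Step 3: subdivision.** Apply Proposition 4.1 to $W$ and $N$. Since $Z\subset N\cap W$, each $\varphi_x$ is a morphism $t_x\to t_{m(x)}$ in $\mathcal T(R)$. By property (1), the functor $m:\mathcal Q^{\rm op}\to\mathcal I^{\rm op}$ is cofinal. So the image of $\alpha$ in $\Psi(R,F_v)$ comes from the first term of
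$$\operatorname*{colim}_{\mathcal Q^{\rm op}}R\Gamma_{W\setminus Z}\big(Y^{m(x)}\setminus Z,F''_{m(x)}\big)\to\operatorname*{colim}_{\mathcal Q^{\rm op}}R\Gamma_{W_x\setminus Z_x}\big(V_x\setminus Z_x,\varphi_x^{-1}F''_{m(x)}\big)\to\Psi(R,F_v).$$

The sheaf $\varphi_x^{-1}F''_{m(x)}$ vanishes on the open set $V_x\setminus\overline{\varphi_x^{-1}N}$. By property (2), this open set contains $W_x\setminus Z_x$. The middle term is therefore zero by excision. ∎

## 6. Simplicial local rings

**Theorem 6.1.** *Let $B_\bullet$ be a simplicial $k$-algebra with every $B_n$ local. Then*
$$|\mathbb Z(q)^{\rm lse}(B_\bullet)|\to\mathbb Z(q)^{\rm lse}(|B_\bullet|)$$
*is an equivalence.*

This is formal when the maps $B_n\to\pi_0B_\bullet$ are henselian. The rings $L_n$ are only Zariski localizations, so we need an argument.

For an essentially smooth algebra $C$, let $E'(C)=C_*F(\operatorname{Spec}C)$. This is a connective complex with transfers, and $E'(C)\simeq E(C)$ when $C$ is local.

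Let $\mathcal R$ be the full subcategory of $k$-algebras of the form $k[x_1,\dots,x_d][1/g]$ with $g\ne0$. Let $\mathcal E$ be the left Kan extension of $E'|_{\mathcal R}$ to derived $k$-algebras:
$$\mathcal E(B)=\operatorname{Map}(-,B)\otimes_{\mathcal R}E'.\tag{6.1}$$
On essentially smooth algebras, put $\Theta=\operatorname{cofib}(\mathcal E\to E')$. This functor is connective and commutes with filtered colimits. It vanishes on nonzero localizations of polynomial rings.

**Proposition 6.2.** *$\Theta(B)=0$ for every essentially smooth semilocal domain $B$.*

For such a $B$, let $B\langle n\rangle$ be the semilocal ring of the ordinary simplex $\Delta^n_B$ at the closed points of its vertices. The simplicial ring $B\langle\bullet\rangle$ contains a path from $0$ to $1$, so it is a contractible Kan complex.

**Lemma 6.3.** *$|\Theta(B\langle\bullet\rangle)|=0$.*

*Proof.* Evaluation along the path from $0$ to $1$ shows that $\mathcal F\mapsto|\mathcal F(B\langle\bullet\rangle)|$ satisfies the hypothesis of Lemma 2.1.

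A class in $\pi_n|F(B\langle\bullet\rangle)|$ is represented by one finite correspondence over $B\langle n\rangle$. Its support has finitely many closed points. Since $q\geq1$ and $k$ is infinite, its image in $\mathbb P^q$ misses some $v\in\mathbb A^q(k)$. The class then dies in $F_v$. Lemma 2.1 gives $|E'(B\langle\bullet\rangle)|=0$.

Next let $R=k[x_1,\dots,x_d][1/g]\in\mathcal R$. We claim that the simplicial set $\operatorname{Hom}_k(R,B\langle\bullet\rangle)$ is contractible. It is nonempty because $R$ has a $k$-point. For $n\ge1$, any boundary can be filled in $B\langle\bullet\rangle^d$. The value of $g$ on the filler is a unit, because it is a unit at every vertex.

By (6.1), $|\mathcal E(B\langle\bullet\rangle)|$ is therefore independent of $B$. For $B=k$ it equals $|E'(k\langle\bullet\rangle)|=0$. ∎

For a monic polynomial $f\in C[T]$ with invertible discriminant, write $C^f=C[T]/(f)$.

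**Lemma 6.4.** *There are maps $\operatorname{Tr}_f:\pi_*\Theta(C^f)\to\pi_*\Theta(C)$, natural in $(C,f)$, with the following property. If $f=(T-\theta)g$, then*
$$\operatorname{Tr}_f(\beta)=\beta|_{T=\theta}+\operatorname{Tr}_g(\beta|_{C^g}).$$

*Proof.* Let $R_0\in\mathcal R$ and let $f\in R_0[T]$ be as above. Consider functors on essentially smooth $k$-algebras $C$ equipped with a map from $R_0$.

For $R\in\mathcal R$, the functor $C\mapsto\operatorname{Hom}_k(R,C^f)$ is corepresented by a Weil restriction. This is obtained from a polynomial ring over $R_0$ by inverting a nonzero norm, so it belongs to $\mathcal R$. Since $\Theta$ vanishes on $\mathcal R$, formula (6.1) and Yoneda's lemma show that the mapping complex from $C\mapsto\mathcal E(C^f)$ to $\Theta$ is zero.

Consequently, every natural transformation $E'(C^f)\to E'(C)$ induces a compatible transformation $\Theta(C^f)\to\Theta(C)$, unique up to homotopy. Apply this to the usual transfer, with $f$ the universal monic polynomial of given degree and $R_0$ the ring of its coefficients with the discriminant inverted. This defines $\operatorname{Tr}_f$.

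The universal ring for factorizations $f=(T-\theta)g$ also belongs to $\mathcal R$. The formula holds for $E'$, so it holds for $\Theta$ by uniqueness. ∎

*Proof of Proposition 6.2.* Suppose the proposition is false. Let $j$ be minimal such that there is a nonzero class $\alpha\in\pi_j\Theta(B)$ for some such $B$.

We first arrange that $B$ is finite étale over a semilocal ring of affine space. The class $\alpha$ extends to a smooth connected affine variety $X\subset\mathbb A^N$, of dimension $d$ say, of which $B$ is a semilocal ring. Choose closed specializations $x_1,\dots,x_l\in X$ of the points defining $B$.

Let $p:X\to\mathbb A^d$ be given by $d$ general polynomials of degree $\le2$. It is finite, because their leading forms have no common zero on the boundary of $X$ in $\mathbb P^N$. It is étale at each $x_i$. For distinct geometric points $x$ and $y$, the value of a quadric at $x$ and its first-order jet at $y$ can be prescribed independently. So the condition that $p(y)=p(x)$ and $p$ ramifies at $y$ has codimension $d+1$ in the space of all $p$. As $y$ varies in dimension $d$, a general $p$ is étale along the whole fibres over the $p(x_i)$.

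Let $B_0$ be the semilocal ring of $\mathbb A^d$ at the $p(x_i)$. The semilocal domain $\mathcal O(X)\otimes_{\mathcal O(\mathbb A^d)}B_0$ maps to $B$, so we may replace $B$ by it. Now $B$ is finite étale over $B_0$. The residue fields are infinite, so $B=B_0^f$ for some $f$, of degree $r$ say. We have $r\ge2$, because $\Theta(B_0)=0$.

By Lemma 6.3 and the minimality of $j$, the map
$$d_0-d_1:\pi_j\Theta(B\langle1\rangle)\to\pi_j\Theta(B)$$
is surjective. After subtracting a constant class, we obtain $u\in B[s]$ with $u(0),u(1)\in B^\times$, and a class
$$\beta\in\pi_j\Theta(B[s][1/u]),\qquad\beta(0)=0,\quad\beta(1)=\alpha .$$

Let $C$ be the Weil restriction of $B[s][1/u]$ from $B$ to $B_0$:
$$C=B_0[s_0,\dots,s_{r-1}]\Big[1\big/\operatorname{Nm}\,u\big(\textstyle\sum_i s_iT^i\big)\Big].$$
Pull $\beta$ back along $s\mapsto\sum s_iT^i$ to a class $\beta'\in\pi_j\Theta(C^f)$. Since $\Theta(C)=0$, we have $\operatorname{Tr}_f\beta'=0$.

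Over $B$ we have $f=(T-\theta)g$, where $\theta$ is the tautological root. Thus $B^f=B\times B^g$. The value of $u$ at the idempotent $(1,0)$ is a unit, so this idempotent defines a $B_0$-algebra map $C\to B$. The image of $\beta'$ in $\pi_j\Theta(B^f)$ restricts to $\beta(1)=\alpha$ on the first factor, and to the pullback of $\beta(0)=0$ on the second. Lemma 6.4 gives $\alpha=0$, a contradiction. ∎

*Proof of Theorem 6.1.* Both $\mathcal E$ and $\mathbb Z(q)^{\rm lse}[2q]$ are left Kan extended from essentially smooth algebras. Let $B$ be a derived algebra with $\pi_0B$ local. Among maps $C\to B$ with $C$ essentially smooth, the local maps from local rings are cofinal: localize $C$ at the preimage of the maximal ideal. For such $C$, Proposition 6.2 gives $\mathcal E(C)\simeq E(C)$. Hence
$$\mathcal E(B)\simeq\mathbb Z(q)^{\rm lse}(B)[2q].$$

Now let $R=k[x_1,\dots,x_d][1/g]$. The space $\operatorname{Map}(R,|B_\bullet|)$ is the union of the components of $|B_\bullet|^d$ on which $g$ is a unit. The maps $B_n\to\pi_0B_\bullet$ are surjections of local rings, so this space is $|\operatorname{Hom}(R,B_\bullet)|$. Formula (6.1) gives $\mathcal E(|B_\bullet|)\simeq|\mathcal E(B_\bullet)|$. ∎

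## 7. Proofs of Theorem A and its corollaries

**Finite fields.** Theorem 3.1 also holds when $k$ is finite. So does Theorem 6.1, provided the residue field of $B_0$ is finitely generated over $k$; this covers all our uses.

To see this, let $\mathcal K(k')$ be the cone of the map in question after base change to an algebraic extension $k'/k$. Let $k_\ell$ be the maximal $\ell$-extension of $k$. For all large primes $\ell$, base change to $k_\ell$ keeps $A$ a domain and keeps the $B_n$ local. Hence $\mathcal K(k_\ell)=0$. Moreover, $\mathcal K$ commutes with filtered unions of fields.

For finite $k'/k$ there is a transfer $\mathcal K(k')\to\mathcal K(k)$ whose composite with restriction is multiplication by $[k':k]$. For Theorem 3.1, it exists because supports defined over $k$ are cofinal. For Theorem 6.1, it exists because $\mathbb Z(q)^{\rm lse}(-\otimes_kk')$ is left Kan extended from smooth algebras, by Weil restriction. So $\pi_*\mathcal K(k)$ is $\ell$-primary torsion for two different primes $\ell$, and it vanishes.

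From now on, $k$ is arbitrary.

*Proof of Theorem A.* If $\pi_0P_\bullet=0$, then $L_\bullet=0$ and Theorem 3.1 is the assertion. Otherwise each $L_n$ is local and essentially smooth. Theorem 6.1 and Lemma 3.2 give
$$|\mathbb Z(q)(L_\bullet)|\simeq\mathbb Z(q)^{\rm lse}(|P_\bullet|).\tag{7.1}$$
Now apply Theorem 3.1. ∎

*Proof of Corollary B.* The map $k\to B$ is split by $B\to k$. So Theorem A and (M4) give
$$z^q(Y^\bullet)\simeq\mathbb Z(q)^{\rm mot}(B,\mathfrak m)[2q-1].$$
The spectral sequence and its rational degeneration are the relative forms of [EM, Theorem 1.1(1),(2)]. Weight zero contributes nothing. ∎

*Proof of Corollary C.* Our cycles are disjoint from $D\subset\Delta^n_D$. So their classes define a map from $z^q_{X,D}[-2q]$ to the stated fibre, before truncation. We check the assertion on stalks. Away from $D$, it is Theorem A with $\pi_0=0$.

At a point of $D$, let $A$ be the local ring of $X$ and let $a$ be an equation of $D$. By Theorem A and (M4), the stalk of $z^q_{X,D}[-2q]$ is
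$$\operatorname{fib}\big(\mathbb Z(q)(A)\to\tau^{\le q}\mathbb Z(q)^{\rm mot}(A/a)\big).$$
This agrees with the untruncated fibre in degrees $\le q$. By (7.1), (M1) and $L_0=A$, the displayed map is surjective on $H^q$. Hence the stalk vanishes in degrees $>q$. ∎

## 8. The groups of Bloch and Esnault

The first assertion of Theorem D is Theorem A for $Q^\bullet=\Delta_0^\bullet$. It remains to compute
$$\mathcal Z=\operatorname{fib}\big(\mathbb Z(q)^{\rm lse}(k\oplus k[1])\to\mathbb Z(q)(k)\big).$$
The calculation is of a familiar kind; compare [Sul].

Over a coefficient ring $\Lambda$, we have $\mathcal O(Q^n_\Lambda)=\operatorname{Sym}M_n$. Here $M_n$ is free on the elements $y_i=x_0+\dots+x_{i-1}$ for $1\le i\le n$, and $|M_\bullet|\simeq\Lambda[1]$. Every simplicial operator sends each $y_i$ to some $y_j$ or to $0$.

For $w\ge1$, let
$$\Omega^i_w=\operatorname{Sym}^{w-i}M_\bullet\otimes\textstyle\bigwedge^iM_\bullet$$
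be the simplicial module of $i$-forms over $\Lambda$ of homogeneous degree $w$. The décalage formulas $L\!\operatorname{Sym}^j(N[1])=(\bigwedge^jN)[j]$ and $L\!\bigwedge^i(N[1])=\Gamma^i(N)[i]$, for $N$ free, give
$$|\Omega_w^i|\simeq\Lambda[w]\ \text{ for }i=w-1,\,w,\qquad|\Omega^i_w|=0\ \text{ otherwise}.\tag{8.1}$$

Let $\iota$ be contraction with the Euler vector field. The Koszul complex $(\Omega^*_w,\iota)$ is exact, so $\iota:|\Omega_w^w|\to|\Omega_w^{w-1}|$ is an equivalence. Since $d\iota=w$ on $\Omega^w_w$, the realized de Rham complex is
$$\mathcal D_w:=|\Omega^*_w|\simeq\operatorname{cofib}(\Lambda\xrightarrow{\,w\,}\Lambda).\tag{8.2}$$

By (8.1) with $i=0$, the map $\mathcal O(Q^\bullet_k)\to k\oplus M_\bullet$ is a weak equivalence. The rings $k\oplus M_n$ are local Artinian. By Theorem 6.1 and (M4), $\mathcal Z$ is the realization of their relative motivic complexes.

By [EM, Theorem 1.6 and the discussion following it], these relative complexes are those of $L\Omega^{<q}_{-/\mathbb Q}[-1]$ in characteristic $0$, and those of $\mathbb Z_p(q)^{\rm syn}$ in characteristic $p$.

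### Characteristic zero

The functor $L\Omega^{<q}_{-/\mathbb Q}$ commutes with realizations. So $\mathcal Z[1]$ is the part of $|\Omega^{<q}_{Q^\bullet_k/\mathbb Q}|$ of positive homogeneous degree.

Take $\Lambda=\mathbb Q$. The part of degree $w$ has a finite filtration with graded pieces
$$\Omega^j_k[-j]\otimes_{\mathbb Q}|\Omega_w^{<q-j}|.$$
By (8.1) and (8.2), $|\Omega_w^{<r}|$ is zero for $r\ne w$, and is $\mathbb Q[1]$ for $r=w$. So only $j=q-w$ contributes, and
$$\mathcal Z\simeq\bigoplus_{j=0}^{q-1}\Omega^j_k[-j].$$
This proves Theorem D(1).

### Perfect fields of characteristic $p$

The complex $\mathcal Z$ is $p$-complete, being the realization of $p$-complete complexes in cohomological degrees $\le q$. Syntomic cohomology commutes with realizations after $p$-completion [AMMN, Theorem 5.1]. So we may compute on $Q_k^\bullet$.

Take $\Lambda=W(k)$. The Frobenius lifts $\phi(y_i)=y_i^p$ are compatible with the simplicial operators. By [BMS, §8, in particular Proposition 8.7], the $q$-th step of the Nygaard filtration is computed by the subcomplex with terms $p^{\max(q-i,0)}\Omega^i$. Let $\mathcal N_w$ be the realization of its part of degree $w$. Then $\mathcal Z$ is the $p$-completed fibre of
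$$\phi_q-\operatorname{can}:\bigoplus_{w\ge1}\mathcal N_w\to\bigoplus_{w\ge1}\mathcal D_w,\tag{8.3}$$
where $\operatorname{can}$ is induced by the inclusion and $\phi_q=\phi/p^q$ sends degree $w$ to degree $pw$. We use three facts.

* **(i)** $\mathcal D_w\simeq W(k)/w$, by (8.2).
* **(ii)** For $w\le q$, the map $\phi_q:\mathcal N_w\to\mathcal D_{pw}$ is an equivalence. Indeed, modulo $p$ and before realization, it is the inverse Cartier isomorphism.
* **(iii)** For $w>q$, the map $\operatorname{can}:\mathcal N_w\to\mathcal D_w$ is an equivalence. Indeed, its cone is built from the $|\Omega^i_w|/p$ with $i\le q-1\le w-2$, and these vanish by (8.1).

Apply (iii) also with $q+1$ in place of $q$. Since $\phi_q=p\phi_{q+1}$ on the next step of the Nygaard filtration, $\phi_q$ is divisible by $p$ for $w>q+1$. On the part of (8.3) with $w>q$, the operator $\phi_q\circ\operatorname{can}^{-1}$ is therefore nilpotent modulo $p$. So this part contributes nothing after $p$-completion.

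The quotient is a map of ordinary abelian groups
$$\bigoplus_{w\le q}\mathcal N_w\to\bigoplus_{w\le q}\mathcal D_w .$$
By (i), $\mathcal D_w=0$ for $p\nmid w$. By (ii), the restriction to $\bigoplus_{pw\le q}\mathcal N_w$ is triangular with isomorphisms on the diagonal, so it is bijective. Hence $\mathcal Z$ is concentrated in degree $0$, and
$$H^0(\mathcal Z)\cong\bigoplus_{q/p<w\le q}W(k)/pw.$$

For each $d\le q$ prime to $p$, exactly one integer $w=dp^{s-1}$ occurs in this sum, and it contributes the $p$-typical Witt vectors $W_s(k)$. This is the $p$-typical decomposition of $\mathbb W_q(k)$. Theorem D(2) follows. ∎
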